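\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[KdV equation with semibounded data]{KdV equation with semibounded initial data: a Szeg\H{o}-type criterion and an inverse spectral formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KdV equation with arbitrary real initial data whose Schr\"odinger operator is bounded from below. No decay, smoothness or growth restriction is assumed. We show that the solution and its Lax eigenfunction exist for all positive times, as limits of classical ones, if and only if certain logarithmic integrals of the initial transfer matrix converge. The solution is then recovered from the Weyl functions of the data by an extremal problem for entire functions. For data that are $O(x^{-\alpha})$ at $+\infty$ the criterion holds when $\alpha>-1/2$, and it can fail when $\alpha=-1/2$.
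\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Zakharov and his coauthors \cite{DZZ} asked whether the \emph{inverse scattering transform} (IST) for the \emph{KdV equation}
\begin{equation}\label{KdV}
\begin{cases}
\partial_tu-6u\partial_xu+\partial_x^3u=0,\\
u(x,0)=q(x)
\end{cases}
\end{equation}
can be extended to data that are neither decaying nor periodic. The method goes back to \cite{GGKM}, \cite{Lax}. It rests on the fact that (\ref{KdV}) is the compatibility condition of the \emph{Lax system}
\begin{equation}\label{Lax}
\LL_u\psi:=-\partial_x^2\psi+u\psi=z\psi,\qquad
\partial_t\psi=P\psi:=(-4\partial_x^3+6u\partial_x+3u_x)\psi .
\end{equation}

Rybkin \cite{Ryb} gave a one-sided answer. He assumed that $q$ is locally bounded, that $q\ge-h^2$, and that $q(x)=O(x^{-\alpha})$ at $+\infty$ with $\alpha>4$. He proved that the solutions with data $q1_{(b,\infty)}$ then converge, as $b\to-\infty$, to a classical solution given by the Fredholm determinant of a Hankel operator. Grudsky and Rybkin \cite{GR} relaxed the decay to $\int^\infty x^{5/2}|q|<\infty$. Singular data supported on a left half line are treated in \cite{GRR}, and the IST for summable and for square integrable data is the subject of \cite{Ryb26} and \cite{L2}. All these results need decay at $+\infty$.

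Without decay, the available theories need smoothness or some special structure. Kotani \cite{Kot} constructed the flow for data whose Weyl functions have high order asymptotic expansions near the spectrum. This covers bounded data with sufficiently many bounded derivatives, and Kong, Kotani and Zhang \cite{KKZ} extended it to certain smooth data unbounded from below. Wang \cite{Wang} obtained global classical solutions for data in $W^{72,\infty}$. For rough data, Killip and Vi\c{s}an \cite{KV} proved well-posedness in $H^{-1}(\R)$. Their method has been adapted to white noise \cite{KMV} and to $H^{-1}$ perturbations of regular backgrounds \cite{Lau}.

We keep the lower bound on the data and ask what exactly is needed at $+\infty$. Our only standing assumption is the following.

\begin{condition}\label{Cond}
$q$ is a real distribution in $H^{-1}_{\loc}(\R)$, and $\LL_q\ge-h^2$ for some $h\ge0$ in the sense of quadratic forms on $C_c^\infty(\R)$.
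\end{condition}

Every locally integrable $q\ge-h^2$ qualifies. Let $Y(x,z)=(Y_1,Y_2)$ be the solutions of $\LL_qY=zY$ with Cauchy data $(1,0)$ and $(0,1)$ at $x=0$ (see Subsection \ref{Weyl}). Put
\begin{equation}\label{Szego}
\Lambda(y,k)=\frac12\log\Big(1+\int_0^y|Y(x,k^2)|^2dx\Big),\qquad
I(B)=\int_1^\infty\Lambda(Bk^2,k)\,\frac{dk}{k^2},
\end{equation}
and
\[
B_*=\sup\{B\ge0:\ I(B)<\infty\}\in[0,\infty].
\]
Thus $I(B)$ is a logarithmic integral of Szeg\H{o} type, taken along the parabola $y=Bk^2$.

As in \cite{Ryb} and \cite{KV}, solutions are understood as limits. An \emph{approximating sequence} consists of real compactly supported $q_n\in H^{-1}(\R)$ such that $\LL_{q_n}\ge-h^2$ and $q_n\to q$ in $H^{-1}_{\loc}$. We call it \emph{$T$-admissible} if, for some $B>12T$, the integrals $I(B)$ formed with $q_n$ converge at infinity uniformly in $n$. Let $u_n$ be the solution of (\ref{KdV}) with data $q_n$ given by \cite{KV}. Fix $z_0=-h^2-2$. If $q_n$ is smooth, let $\psi_n(x,t)$ be the solution of (\ref{Lax}), with $u=u_n$ and $z=z_0$, that is square integrable at $-\infty$ and has $\psi_n(0,0)=1$.

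Our spectral data are the Weyl functions $m_\pm$ of $\LL_q$. They determine the $2\times2$ spectral measure $\Sigma$ of $\LL_q$. For an entire function $F=(F_1,F_2)$ put $F_\pm=F_1\pm m_\pm F_2$. Let $\mathcal B(x,t)$ be the space of entire $F\in L^2(\Sigma)$ of finite order such that
\begin{equation}\label{type}
\log\big|F_-(k^2)\,e^{i(kx+4k^3t)}\big|\le o(|k|),\qquad k\to\infty,
\end{equation}
uniformly in each sector $\delta\le\arg k\le\pi-\delta$. Define
\begin{equation}\label{extremal}
\mathcal R(x,t)=\sup\big\{|F_-(z_0)|^2:\ F\in\mathcal B(x,t),\ \|F\|_{L^2(\Sigma)}\le1\big\}.
\end{equation}
As in the classical IST, $x$ and $t$ enter only through the cubic exponential.

\begin{theorem}[Main Theorem]\label{MainThm}
Let $q$ satisfy Hypothesis \ref{Cond}.

\emph{(i)} Let $0<T<B_*/12$. Then smooth $T$-admissible sequences exist. If $q\in L^1_{\loc}$ and $q\ge-h^2$, the truncations $q1_{(b_n,a_n)}$ are $T$-admissible whenever $b_n\to-\infty$ and $a_n\to+\infty$. For every $T$-admissible sequence,
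\[
u_n\to u\quad\text{in }L^1(0,T;H^{-1}_{\loc}),
\]
and, if the $q_n$ are smooth, $\psi_n\to\psi$ in $L^2(0,T;L^2_{\loc})$. The limits do not depend on the sequence. For $t$ outside a null set, $\LL_{u(\cdot,t)}$ is unitarily equivalent to $\LL_q$ and
\begin{equation}\label{formula}
\psi=\sqrt{\partial_x\mathcal R},\qquad u=z_0+\frac{\partial_x^2\psi}{\psi}.
\end{equation}
At $t=0$ this formula returns $q$, and $\mathcal R(\cdot,t)\to\mathcal R(\cdot,0)$ locally uniformly as $t\to0$ outside the null set.

\emph{(ii)} Let $t>B_*/6$. Then for every smooth approximating sequence and every bounded open interval $J$,
\[
\|\psi_n(\cdot,t)\|_{L^2(J)}\to\infty,\qquad\|u_n\|_{L^2(J\times(0,t))}\to\infty .
\]
\end{theorem}

Consequently, the pair $(u,\psi)$ exists as such a limit on every interval $[0,T]$ \emph{if and only if} $I(B)<\infty$ for all $B$. It exists on some interval $[0,T]$ \emph{if and only if} $I(B)<\infty$ for some $B>0$. In the scale used in \cite{Ryb} this gives the following.

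\begin{corollary}\label{Cor}
Under Hypothesis \ref{Cond} we have $B_*=\infty$ if $\int^\infty q(x)^2x^{-2}\log x\,dx<\infty$, in particular if
\[
q(x)=O(x^{-\alpha}),\quad x\to+\infty,\qquad\text{for some }\alpha>-1/2 .
\]
The same holds if $q(x)=o(x)$ and $\int^\infty|q'(x)|x^{-3/2}dx<\infty$. On the other hand, there is a function with $0\le q(x)\le2|x|^{1/2}$ for which $B_*=0$.
\end{corollary}

Under the assumptions of \cite{Ryb} or \cite{GR} one may remove the truncation first at $+\infty$ and then at $-\infty$, so $u$ is the classical solution found there. Classical smoothness cannot persist in our generality. Indeed, all real $L^2$ data are covered, and by time reversibility $u(\cdot,1)$ can then be any real $L^2$ function.

The proof compares a Weyl solution at time $t$ with the opposite Weyl solution at time $0$. Their product, divided by the Wronskian, differs from a Cauchy integral by an entire function. We estimate that function by the maximum principle, using that it can be large only in a thin strip. This device is borrowed from de Branges' proof of his ordering theorem \cite{dB}, and the spaces $\mathcal B(x,t)$ are modeled on de Branges spaces (see \cite{Rem} for the Schr\"odinger case). The picture in which each energy is attached to one point of the initial profile comes from Lax and Levermore \cite{LL}. Curves on which the cubic exponential stays bounded are used in \cite{Kot}. Our compactness argument is a form of Kato's local smoothing \cite{Kato} (compare \cite{KV}), with a density related to the entropy function of Bessonov and Denisov \cite{BD}.

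Section \ref{classical} collects background on Weyl solutions and the Lax system. Section \ref{semibounded} deals with the initial data. Theorem \ref{MainThm} and Corollary \ref{Cor} are proved in Section \ref{main}. Section \ref{conclusions} lists what remains open.

\section{Weyl solutions and the classical IST}\label{classical}

We write $z=k^2$ and $k=p+i\eta$, and $\|\cdot\|_J$ is the norm in $L^2(J)$.

\subsection{Titchmarsh--Weyl theory (\cite{EGNT})}\label{Weyl}

Write $q=Q'$ with $Q\in L^2_{\loc}$. The Cauchy data of a solution $\psi$ are the values of $\psi$ and of the quasi-derivative $\psi'-Q\psi$. Adding a constant to $Q$ multiplies $Y$ by a constant matrix and changes neither $B_*$ nor $\mathcal R$.

Under Hypothesis \ref{Cond}, $\LL_q$ is in the limit point case at both ends \cite{HM}. For $z\notin[-h^2,\infty)$ the \emph{Weyl solutions} $\psi_\pm=Y_1\pm m_\pm Y_2$ are square integrable at $\pm\infty$. The functions $m_\pm$ are Herglotz, and $\psi_\pm>0$ for real $z<-h^2$. Put
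\begin{equation}\label{M}
e_\pm=\binom{1}{\pm m_\pm},\qquad W=\det(e_+,e_-)=-m_+-m_-,\qquad
M=\frac{e_+e_-^\top+e_-e_+^\top}{2W}.
\end{equation}
The measure $\Sigma$ is the one in the Herglotz representation of $M$. The map $f\mapsto\int fY\,dx$ extends to a unitary operator from $L^2(\R)$ onto $L^2(\Sigma)$, which turns $\LL_q$ into multiplication by the independent variable.

If $F,G\in L^2(\Sigma)$ are entire, then
\begin{equation}\label{entire0}
\frac{F_-(z)G_+(z)}{W(z)}-\int\frac{F(\lambda)\,d\Sigma(\lambda)\,G(\lambda)^\top}{\lambda-z}\quad\text{is entire.}
\end{equation}
Indeed, $F_-G_+/W-FMG^\top$ is entire. Near a bounded interval, $M$ differs by an analytic function from the Cauchy integral of $\Sigma$ over a larger interval. The two singular terms then combine into an integral of difference quotients.

If $q_n\to q$ in $H^{-1}_{\loc}$, we choose $Q_n\to Q$ in $L^2_{\loc}$. The fundamental systems then converge locally uniformly, and so do the Weyl discs. In the limit point case this forces the Weyl functions to converge (cf.\ \cite{GRR}).

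\subsection{The Miura factorization}

A potential with $\LL_u\ge0$ can be written as $u=v'+v^2$ with real $v\in L^2_{\loc}$ \cite{KPST}. For a solution of $\LL_u\psi=k^2\psi$ put $\psi^{[1]}=\psi'-v\psi$. Then
\begin{equation}\label{energy}
(\psi^{[1]}\overline\psi)'=|\psi^{[1]}|^2-k^2|\psi|^2 .
\end{equation}
Integrating against the square of a cutoff gives
\begin{equation}\label{Cacc}
\|\psi^{[1]}\|_J\le C(|k|+1/\delta)\|\psi\|_{J_\delta},
\end{equation}
where $J_\delta$ is the $\delta$-neighborhood of the interval $J$ and $C$ is absolute. Averaging the constant Wronskian of two solutions over the middle third of $J$, we get
\begin{equation}\label{Wr}
|\psi^{[1]}\tilde\psi-\psi\tilde\psi^{[1]}|\le C(1+|k|)\|\psi\|_J\|\tilde\psi\|_J,
\end{equation}
where $C$ depends only on the length of $J$.

The functions $\gamma_\pm=\psi\pm i\psi^{[1]}/k$ satisfy
\begin{equation}\label{Dirac}
\gamma_\pm'=\mp ik\gamma_\pm+v\gamma_\mp,\qquad
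(|\gamma_+|^2-|\gamma_-|^2)'=2\eta(|\gamma_+|^2+|\gamma_-|^2).
\end{equation}
By the second identity, for $\eta>0$ the quantities
\begin{equation}\label{mono}
e^{2\eta y}\int_y^\infty\big(|\psi_+|^2+|\psi_+^{[1]}/k|^2\big),\qquad
e^{2\eta y}\int_{-\infty}^{-y}\big(|\psi_-|^2+|\psi_-^{[1]}/k|^2\big)
\end{equation}
are nonincreasing in $y$. By the first identity and Gronwall's inequality,
\begin{equation}\label{local}
|Y(x,k^2)|+(1+|k|)^{-1}|Y^{[1]}(x,k^2)|\le Ce^{|\eta x|}
\end{equation}
for $x$ in a bounded set. The constant is uniform over semibounded potentials with a common lower bound and with $Q$ in a bounded subset of $L^2_{\loc}$. To see this, note that testing $v'+v^2=u$ against the square of a cutoff bounds $v$ in $L^2_{\loc}$.

\subsection{The Lax system for regular data}

Call $q$ \emph{regular} if $\LL_q\ge1$ and $q-c_0\in C_c^\infty$ for some constant $c_0$. Then $u-c_0$ is a Schwartz function of $x$, and $\LL_{u(\cdot,t)}\ge1$. The skew-adjoint operators $P(t)$ generate a unitary propagator $U(t,s)$ on $L^2(\R)$.

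The system (\ref{Lax}) has a unique solution $Y(x,t,z)$ with $Y(x,0,z)=Y(x,z)$. It is entire in $z$, real for real $z$, and has Wronskian $1$. For $k\in\C^+$ put
\[
\psi_\pm(x,t,k)=Y_1(x,t,k^2)\pm m_\pm(k^2)Y_2(x,t,k^2),
\]
where $m_\pm$ always belong to the initial data. The Wronskian of $\psi_\pm$ is $W$ at all times.

By the classical IST \cite{GGKM}, $\psi_\pm$ remain Weyl solutions. More precisely, let $\zeta=\sqrt{k^2-c_0}\in\C^+$, and let $f_\pm\sim e^{\pm i\zeta x}$ be the Jost solutions for $u-c_0$. Then
\[
\psi_\pm(x,t,k)=e^{\pm i(4\zeta^3+6c_0\zeta)t}f_\pm(x,t,\zeta)/f_\pm(0,0,\zeta).
\]
As $k\to\infty$ we have $\zeta=k+o(1)$ and $4\zeta^3+6c_0\zeta=4k^3+o(1)$, and $e^{\mp i\zeta x}f_\pm\to1$ \cite{DT}. Hence, for $f\in L^2$ supported in $[a,b]$, the functions
\begin{equation}\label{Jost}
e^{i(kb+4k^3t)}\int f\psi_-(x,t,k)\,dx,\qquad e^{-i(ka+4k^3t)}\int f\psi_+(x,t,k)\,dx,\qquad\frac1W
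\end{equation}
are analytic in $\C^+$ and bounded for large $|k|$. These bounds depend on $q$, and we use them only qualitatively.

\begin{lemma}\label{entire}
Let $q$ be regular, and let $f,g\in L^2$ have compact support and norm $1$. There is a complex measure $\mu$ on $[1,\infty)$, of total variation at most $1$, such that for both signs
\[
K_\pm(k):=\frac1W\int f\psi_\pm(x,t,k)\,dx\int g\psi_\mp(y,0,k)\,dy=E_\pm(k)+\int\frac{d\mu(\lambda)}{\lambda-k^2},
\]
where $E_\pm$ are even entire functions. In particular $|K_\pm-E_\pm|\le1/\eta$ in $\C^+$.
\end{lemma}

\begin{proof}
Let $\Psi_\pm(x,t)=W^{-1}\psi_\pm(x,t)\int g\psi_\mp(y,0)\,dy$. Then
\[
S:=\Psi_--\Psi_+=\int\big(Y_2(x,t)Y_1(y,0)-Y_1(x,t)Y_2(y,0)\big)g(y)\,dy
\]
is entire in $z$. Take a smooth $\chi$ equal to $1$ near $-\infty$ and to $0$ near $+\infty$, and put $\Phi=\chi\Psi_-+(1-\chi)\Psi_+$. This is a Schwartz function of $x$, and $(\partial_t-P)\Phi=-[P,\chi]S$.

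The right-hand side is compactly supported and entire in $z$. By the formula for the Green function, so is $\Phi(\cdot,0)-(\LL_q-z)^{-1}g$. Duhamel's formula now shows that $\Phi(\cdot,t)-U(t,0)(\LL_q-z)^{-1}g$ is an entire $L^2$-valued function. Also, $\Psi_\pm-\Phi$ are cutoff multiples of $S$. It remains to apply the spectral theorem to $\int f\,U(t,0)(\LL_q-z)^{-1}g\,dx$, and to note that $|\lambda-k^2|\ge\eta$ for $\lambda\ge1$.
\end{proof}

\section{Semibounded potentials}\label{semibounded}

\subsection{Admissible sequences}

\begin{lemma}\label{adm}
Let $12T<B_*$. Then a $T$-admissible sequence exists. If $q\in L^1_{\loc}$ and $q\ge-h^2$, all the truncations in Theorem \ref{MainThm} are $T$-admissible.
\end{lemma}

\begin{proof}
Fix $12T<B<B_1<B_*$ and write $q+h^2=v'+v^2$. For $a_n\in(n,n+1)$ let $J_n=(-n,a_n)$, $v_n=v1_{J_n}$ and $q_n=v_n'+v_n^2-h^21_{J_n}$. This is an approximating sequence. Its fundamental system equals $Y$ on $J_n$. To the right of $a_n$ it is the free solution with Cauchy data $Y(a_n)$, $Y^{[1]}(a_n)$.

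Let $\Lambda_n$ be the function (\ref{Szego}) for $q_n$, and put $k_n=\sqrt{n/B}$. Then $\Lambda_n(Bk^2,k)=\Lambda(Bk^2,k)$ for $1\le k\le k_n$. For large $n$ and $k\ge k_n$ we have $n+2\le B_1k^2$ and
\[
\Lambda_n(Bk^2,k)\le\Lambda(B_1k^2,k)+\log\big(1+|Y(a_n,k^2)|+|Y^{[1]}(a_n,k^2)|\big)+C\log k .
\]
By Jensen's inequality and (\ref{Cacc}), the mean of the middle term over $a_n\in(n,n+1)$ is at most $\Lambda(B_1k^2,k)+C\log k$. So $a_n$ can be chosen such that
\[
\int_{k_n}^\infty\Lambda_n(Bk^2,k)\frac{dk}{k^2}\le\int_{k_n}^\infty\big(2\Lambda(B_1k^2,k)+C\log k\big)\frac{dk}{k^2}\to0 .
\]
For each fixed $n$ the integral converges, since $\Lambda_n(Bk^2,k)=O(\log k)$ by (\ref{local}). This proves admissibility.

Now let $q\ge-h^2$ be a function, $k\ge1$ and $\lambda=\sqrt{k^2+h^2}$. By Sturm comparison, a real solution satisfies, for one choice of the sign,
\[
|\psi(a\pm s)|\ge|\psi(a)|\cos\lambda s+|\psi'(a)|\lambda^{-1}\sin\lambda s,\qquad0\le s\le1/\lambda .
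\]
Therefore
\begin{equation}\label{Sturm}
|Y(a,k^2)|+|Y'(a,k^2)|\le Ck^2e^{\Lambda(a+1,k)},\qquad a\ge1 .
\end{equation}
The previous argument then applies to $q1_{(b_n,a_n)}$ with arbitrary endpoints.
\end{proof}

We make two reductions. First, mollify $q_n$ with a nonnegative kernel of width $\epsilon$. This preserves the bound $\LL_{q_n}\ge-h^2$. By (\ref{local}), the integrand $\Lambda(Bk^2,k)$ of the mollified potential is at most $C_n\log(2k)$, uniformly in $\epsilon\le1$. It therefore converges in $L^1((1,\infty),k^{-2}dk)$ as $\epsilon\to0$. By \cite{KV}, the solution map is continuous from $H^{-1}(\R)$ to $C([0,T];H^{-1}(\R))$. Taking $\epsilon=\epsilon_n$ small, we see that smooth admissible sequences exist and that it suffices to treat them.

Second, apply the Galilean transformation $u(x,t)\mapsto u(x+6c_0t,t)+c_0$ with $c_0=h^2+1$. It makes all $q_n$ regular and moves $z_0$ to $-1$, that is, to $k=i$. It preserves $B_*$, and it preserves admissibility after a small decrease of $B$. It is compatible with (\ref{type}), because $\tilde k^2=k^2+c_0$ implies $\tilde kx+4\tilde k^3t=k(x+6c_0t)+4k^3t+o(1)$.

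\emph{Conventions.} Until further notice we work with one member of a convergent sequence of regular data and omit the index $n$. Constants $C$ are independent of $n$, of $k$ and of $t\in[0,T]$. They may depend on the sequence, on $T$ and $B$, and on bounded ranges of the points $a,b,x$. The symbol $\Pi$ stands for any factor of the form
\[
\Pi=\big((1+|k|)(1+1/\eta)\big)^C,\qquad k\in\C^+ .
\]
In the Miura factorization we take for $v(\cdot,t)$ the logarithmic derivative of the left Weyl solution at $z=0$.

The Herglotz functions $m_\pm$ and $1/W$ converge as $n\to\infty$, and their measures are supported in $[1,\infty)$. Together with (\ref{Dirac}) and (\ref{mono}) this gives
\begin{equation}\label{basic}
|m_\pm|+|W|+|W|^{-1}\le\Pi,\qquad\|\psi_+(\cdot,0,k)\|_{(y,\infty)}\le\Pi e^{-y\eta},\quad y\ge0 .
\end{equation}
In particular, $|Y|$ and $|\psi_+|+|\psi_-|$ are comparable up to a factor $\Pi$.

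Let $\Gamma$ be the curve $\eta=1/(2+2p^2)$, and let $\mathcal D$ be the domain above it. Between $\R$ and $\Gamma$ we have $|e^{i(kx+4k^3t)}|\asymp1$, and on $\Gamma$ we have $\Pi\le|k+2i|^C$. We use two standard facts repeatedly.
\begin{itemize}
\item The maximum principle holds in $\mathcal D$ for subharmonic functions bounded above by $O(\log|k+2i|)$.
\item If $E$ is entire and $\log|E|\le A(1+\log^+|\eta|^{-1})$ on the unit circle about $k$, then $\log|E(k)|\le CA$. We call this the \emph{mean value bound}.
\end{itemize}

\subsection{Consequences of the Szeg\H{o} condition}

In this subsection the sequence is $T$-admissible with constant $B$. Fix $B'\in(12T,B)$. Put $\omega(p)=\Lambda(Bp^2,p)$, and let $\mathcal P\omega$ be its Poisson integral in $\C^+$. For real $s$ we have $|s-k|^2\ge c(\eta/|k|)^2(s^2+|k|^2)$. Hence
\begin{equation}\label{Poisson}
\mathcal P\omega(k)\le\varepsilon(|k|)\,|k|^2/\eta,\qquad|k|\ge1,
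\end{equation}
where $\varepsilon$ is bounded, independent of $n$, and tends to $0$ at infinity.

\begin{lemma}\label{static}
Let $y\ge1$, $\varrho\ge1$ and $B\varrho^2\ge y+1$. For $|k|\le\varrho$ and every solution of $\LL_q\psi=k^2\psi$,
\begin{equation}\label{disc}
\Lambda(y,k)\le Cy\varrho,\qquad\|\psi\|_{(y-1,y)}\le e^{C\varrho}\|\psi\|_{(y,y+1)} .
\end{equation}
Moreover,
\begin{equation}\label{onGamma}
\Lambda(B'p^2+2,k)\le\mathcal P\omega(k)+C,\qquad k\in\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $V\ge0$ be a continuous subharmonic function of $z=k^2$. Suppose that $V\le\ell|\eta|+O(1)$ with $\ell\ge1$, and that $V\le2\omega$ for real $k$ with $|k|\ge\varrho$. We claim that $V\le C\ell\varrho$ for $|k|\le\varrho$.

For $\sigma\in[2\varrho,3\varrho]$ use the variable $\zeta=\sqrt{k^2-\sigma^2}\in\C^+$. The function $V-\ell\im\zeta$ is bounded above, so it is majorized by its Poisson integral. For $|k|\le\varrho$ we have $\varrho\le\im\zeta\le|\zeta|\le4\varrho$, whence
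\[
V\le4\ell\varrho+C\varrho\int_\sigma^\infty\frac{\omega(s)}{s^2}\,\frac{s\,ds}{\sqrt{s^2-\sigma^2}} .
\]
The mean of $1_{s>\sigma}\,s(s^2-\sigma^2)^{-1/2}$ over $\sigma$ is bounded by an absolute constant. This proves the claim.

Taking $V=\Lambda(y,\cdot)$ and $\ell=y$ gives the first bound in (\ref{disc}). Next let $S(x,x')=Y_1(x)Y_2(x')-Y_2(x)Y_1(x')$. Take $V=\frac12\log(1+\|S\|^2)$, with the norm of $L^2((y-1,y+1)^2)$. Here $\ell=2$ and $V\le2\Lambda(y+1,\cdot)$, so $\|S\|\le e^{C\varrho}$. Up to sign, $\psi(x)$ is the Wronskian of $\psi$ and $S(x,\cdot)$. Thus (\ref{Wr}) on $(y,y+1)$ gives the second bound.

For bounded $p$, (\ref{onGamma}) follows from (\ref{local}). For large $|p|$ put $y=B'p^2+2$ and $\varrho=\sqrt{(y+1)/B}$, so that $|p|-\varrho\ge c|p|$. On the real line $\Lambda(y,\cdot)\le\omega+Cy\varrho1_{[-\varrho,\varrho]}$. Therefore
\[
\Lambda(y,k)\le y\eta+\mathcal P\omega(k)+Cy\varrho^2\eta/p^2\le\mathcal P\omega(k)+C .\qedhere
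\]
\end{proof}

\section{The IST for the KdV equation with semibounded initial data}\label{main}

\subsection{Fundamental estimates for the Weyl solutions}

We begin with $\psi_+$, for which admissibility is not needed. The subtraction in the next proof plays the same role as the integral over the negative spectrum in the symbol of the Hankel operator in \cite{Ryb}.

\begin{lemma}\label{Toeplitz}
Let $0\le t\le T$, $d=20T+4$ and $\Theta(\zeta)=4t\zeta^3+d\zeta$. Let $E$ be even and entire. Let $\mu$ be a complex measure on $\R$ of total variation at most $1$, with support bounded from below. Suppose that
\[
e^{-i\Theta(\zeta)}\Big(E(\zeta)+\int\frac{d\mu(\lambda)}{\lambda-\zeta^2}\Big)
\]
is bounded for large $\zeta\in\C^+$. Then $|E(\zeta)|\le C(1+|\zeta|)$ for $|\im\zeta|\le1$. The constant depends only on $T$ and on an upper bound for $e^{d\kappa-4t\kappa^3}$ over all $\kappa>0$ with $-\kappa^2\in\supp\mu$.
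\end{lemma}

\begin{proof}
We use $\Gamma$ and $\mathcal D$ in the $\zeta$-plane. The function
\[
\rho(\zeta)=\int_{\lambda\ge0}\frac{d\mu(\lambda)}{\lambda-\zeta^2}
+\int_{\lambda<0}\frac{1-e^{i\Theta(\zeta)-i\Theta(i\sqrt{-\lambda})}}{\lambda-\zeta^2}\,d\mu(\lambda)
\]
is analytic in $\C^+$. Between $\Gamma$ and the line $\im\zeta=1$ we have $|\zeta|\ge1/2$ and $|\rho|\le C|\zeta+2i|$. Indeed, $|\lambda-\zeta^2|\ge|\zeta|\im\zeta$ in the first integral. In the second, with $\lambda=-\kappa^2$, the denominator is at least $|\zeta-i\kappa|/2$ in modulus and the numerator is at most $C\min(1,|\zeta-i\kappa|)$.

By assumption $\phi=e^{-i\Theta}(E+\rho)$ is bounded in $\mathcal D$. Let $A=\sup_\Gamma|\phi|/|\zeta+2i|$. Then $|\phi|\le A|\zeta+2i|$ in $\mathcal D$, so
\[
|E|\le(Ae^{4T-d}+C)|\zeta+2i|\qquad\text{on }\im\zeta=1 .
\]
Since $E$ is even, three times this bound holds on $\im\zeta=-1$. By the assumption and the mean value bound, $E$ is bounded in the strip between these lines. The Phragm\'en--Lindel\"of principle gives
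\[
|E|\le3(Ae^{4T-d}+C)|\zeta+2i|,\qquad|\im\zeta|\le1 .
\]
On $\Gamma$ we have $|e^{-i\Theta}|\le e^{6T+d/2}$. Hence $A\le3e^{-2}A+C$, and so $A\le C$.
\end{proof}

\begin{proposition}\label{plus}
For $0\le t\le T$ and $k\in\C^+$,
\begin{equation}\label{plus1}
\|\psi_+(\cdot,t,k)\|_{(a,\infty)}\le\Pi\,|e^{i(ka+4k^3t)}| .
\end{equation}
If $t\in(0,T]$ is fixed, $k_0\ge0$ and $|k^2-k_0^2|\le1$, then
\begin{equation}\label{plus2}
\|\psi_+(\cdot,t,k)\|_{(a,\infty)}\,\|\psi_-(\cdot,0,k)\|_{(-\infty,\,a+6tk_0^2-d)}\le\Pi ,
\end{equation}
where $\Pi$ may depend on $t$ but not on $k_0$.
\end{proposition}

\begin{proof}
In Lemma \ref{entire} take $f$ supported in $[a,\infty)$ and $g$ supported in $(-\infty,y]$, where $y=a+6tk_0^2-d$. Put $\zeta^2=k^2-k_0^2$. Then $k(a-y)+4k^3t=\Theta(\zeta)+o(1)$. By (\ref{Jost}), Lemma \ref{Toeplitz} applies to $E_+$ as a function of $\zeta$, with $\mu$ shifted by $-k_0^2$. Thus $|K_+|\le C(1+|\zeta|)+1/\eta$ for $|\im\zeta|\le1$. Taking suprema over $f$ and $g$ gives (\ref{plus2}).

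If $k_0=0$, the measure has no mass on the negative half line. So (\ref{plus2}) then holds for all $0<\eta\le1$, uniformly in $t\in[0,T]$. In this strip $\|\psi_-(\cdot,0,k)\|_{(y-1,y)}\ge1/\Pi$ by (\ref{Wr}), (\ref{local}) and (\ref{basic}). This proves (\ref{plus1}) on and below $\Gamma$. The maximum principle for the second function in (\ref{Jost}) extends it to $\mathcal D$.
\end{proof}

The next estimate is the heart of the paper.

\begin{proposition}\label{minus}
For a $T$-admissible sequence and $0\le t\le T$,
\begin{align}
\|\psi_-(\cdot,t,k)\|_{(-\infty,b)}&\le|k+2i|^Ce^{\mathcal P\omega(k)}\,|e^{-i(kb+4k^3t)}|,&&k\in\mathcal D,\label{minus1}\\
\|\psi_-(\cdot,t,k)\|_{(-\infty,b)}&\le\Pi e^{C|k|^3},&&k\in\C^+.\label{minus2}
\end{align}
\end{proposition}

\begin{proof}
Fix $f$ of norm $1$ with compact support in $(-\infty,b]$. For integers $y\ge1$ put
\[
\phi(k)=\int f\psi_-(x,t,k)\,dx,\qquad
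\mathcal K_y(k)=\frac{|\phi(k)|}{|W|}\,\|\psi_+(\cdot,0,k)\|_{(y,\infty)},\qquad N_y=\sqrt{y/B'} .
\]
We prove by \emph{downward} induction that
\begin{equation}\label{ind}
\mathcal K_y(k)\le6+1/\eta\qquad\text{for }|p|\le N_y,\ 0<\eta\le N_y,
\end{equation}
for all $y\ge y_0$, where $y_0$ does not depend on $n$, $t$ or $f$. Choose $\delta\in(0,1/2)$ with $12T(1+\delta)^2<B'$, and write $N=N_y$.

\emph{Step 1: a sufficient condition.} For $y\ge y_0$, (\ref{ind}) follows from the two bounds
\begin{align}
\mathcal K_y&\le1,&&|p|\le(1+\delta)N,\quad\sqrt N\le\eta\le N,\label{A}\\
\log\mathcal K_y&\le N^4(1+\log^+\eta^{-1}),&&|p|\le2N,\quad0<\eta\le2N.\label{B}
\end{align}
To see this, take $g$ of norm $1$ with compact support in $[y,\infty)$, and let $E=E_-$ be the even function from Lemma \ref{entire}. By (\ref{A}), $|E|\le2$ for $|p|\le(1+\delta)N$ and $\sqrt N\le|\eta|\le N$. By (\ref{B}) and the mean value bound, $\log|E|\le CN^4$ in the rectangle $|p-N|\le\delta N$, $|\eta|\le\sqrt N$.

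On this rectangle consider
\[
E(k)\exp\big(-\cosh\big((k-N)/\sqrt N\big)\big).
\]
The exponential factor has modulus at most $1$. It is at most $\exp(-\frac12\cosh(\delta\sqrt N))$ on the vertical sides, and at least $1/e$ on the segment $p=N$. For large $N$ the maximum principle gives $|E|\le2e<6$ on that segment. Hence $|E|\le6$ on the boundary of the square $|p|,|\eta|\le N$, and therefore inside it. Taking the supremum over $g$ gives (\ref{ind}).

\emph{Step 2: the start of the induction.} By (\ref{Jost}) and (\ref{basic}),
\[
\mathcal K_y(k)\le\Pi^{C'}\exp\big(\eta(b+12Tp^2-y)\big),
\]
where $C'$ may depend on $n$, $t$ and $f$, but not on $y$. So (\ref{A}) and (\ref{B}) hold for all sufficiently large $y$. The constant $C'$ will not be used again.

\emph{Step 3: the inductive step.} Let $y\ge y_0$, and assume (\ref{ind}) for all integers $y'>y$. Applying (\ref{Wr}) to $\psi_\pm(\cdot,0,k)$ on $(y',y'+1)$, we obtain
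\begin{equation}\label{star}
|\phi(k)|\le\Pi e^{\Lambda(y'+1,k)},\qquad|p|\le N_{y'},\quad0<\eta\le N_{y'} .
\end{equation}
Take $y'=4y$. By (\ref{disc}) and (\ref{basic}), $\mathcal K_y\le\Pi e^{CN^3}$ for $|p|,\eta\le2N$. This implies (\ref{B}).

To prove (\ref{A}), consider the subharmonic function
\[
V(k)=\log\mathcal K_{y+1}(k)+(y+1)\eta+\log|e^{i(kb+4k^3t)}| .
\]
By (\ref{Jost}) and (\ref{basic}), the maximum principle in $\mathcal D$ applies to it. Let $k\in\Gamma$. If $|p|\le N_{y+1}$, the induction hypothesis gives $V\le C\log|k+2i|+(y+1)\eta$. If $|p|>N_{y+1}$, use (\ref{star}) with $y'=\lceil B'p^2\rceil$, and then (\ref{onGamma}). This gives
\begin{equation}\label{phiGamma}
\log|\phi(k)|\le\mathcal P\omega(k)+C\log|k+2i|,
\end{equation}
and by (\ref{basic}) a bound of the same form holds for $V$. On $\Gamma$ we also have $\eta\le C\im(-1/(k+i))$. Consequently
\[
V\le\mathcal P\omega+C\log|k+2i|+Cy\im\frac{-1}{k+i}\qquad\text{in }\mathcal D .
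\]

In the region of (\ref{A}), this and (\ref{Poisson}) give $V\le CN^2/\eta\le CN\eta$. The second bound in (\ref{disc}) gives $\mathcal K_y\le e^{CN}\mathcal K_{y+1}$ there. Therefore
\[
\log\mathcal K_y\le\eta\big(CN+b+12T(1+\delta)^2N^2-B'N^2\big),
\]
which is negative if $y_0$ is large. No constant in this step depends on $y$, $n$, $t$ or $f$. The induction is complete.

\emph{Step 4: conclusion.} Now (\ref{star}) holds for all $y'\ge y_0$. With $y'=\max(y_0,\lceil B'|k|^2\rceil)$ and (\ref{disc}) it yields (\ref{minus2}). It also yields (\ref{phiGamma}) on all of $\Gamma$. The maximum principle for the first function in (\ref{Jost}) then gives (\ref{minus1}).
\end{proof}

By (\ref{plus1}), (\ref{minus2}) and the mean value bound, for every bounded interval $J$,
\begin{equation}\label{order}
\|Y(\cdot,t,k^2)\|_J\le e^{C(1+|k|^3)},\qquad k\in\C .
\end{equation}

\begin{proposition}\label{compact}
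For a $T$-admissible sequence, the functions $v$ form a precompact set in $L^2(J\times(0,T))$ for every bounded interval $J$.
\end{proposition}

\begin{proof}
Let $\kappa\ge1$, $\psi=\psi_-(x,t,i\kappa)$ and $w=\psi_x/\psi$. The Lax system reads
\begin{equation}\label{Riccati}
w_x+w^2=u+\kappa^2,\qquad\partial_t\log\psi=2w^3-6\kappa^2w-w_{xx}.
\end{equation}
The same holds for $\kappa=0$, with $w=v$. By (\ref{energy}), $\psi^{[1]}>0$, so we may write $w-v=\kappa e^\theta$. Subtracting the equations (\ref{Riccati}) for $w$ and for $v$ gives
\begin{gather*}
w=\kappa\cosh\theta-\tfrac12\theta_x,\qquad v=-\kappa\sinh\theta-\tfrac12\theta_x,\\
\theta_t+\theta_{xxx}=\tfrac12\theta_x^3+6\kappa^2\theta_x\sinh^2\theta .
\end{gather*}
The last equation is that of Calogero and Degasperis \cite{CD}. Put $r=\log\psi+\theta/2-\kappa x+4\kappa^3t$. Substitution yields
\begin{gather*}
r_x=\kappa(\cosh\theta-1),\qquad r_t+r_{xxx}=\kappa j,\\
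j:=\tfrac32\theta_x^2\cosh\theta+2\kappa^2(\cosh\theta-1)^2(\cosh\theta+2)\ge0 .
\end{gather*}

By (\ref{energy}),
\[
\psi^2e^\theta=\kappa\int_{-\infty}^x\big(\psi^2+(\psi^{[1]}/\kappa)^2\big).
\]
By (\ref{Cacc}) this is at most $C\kappa\|\psi\|^2_{(-\infty,x+1/\kappa)}$. So (\ref{minus1}) and (\ref{Poisson}) give
\[
r(x,T)\le\kappa\varepsilon(\kappa)+C\log(\kappa+2).
\]
At $t=0$ the function $\gamma_+=\psi+\psi^{[1]}/\kappa$ satisfies $\gamma_+(0)\ge1$ and $|\gamma_+'-\kappa\gamma_+|\le|v|\gamma_+$. Hence $\gamma_+\ge ce^{\kappa x}$ on bounded sets, and so $r(x,0)\ge-C$.

Take a real $\chi\in C_c^\infty$ equal to $1$ on $J$. Then
\[
\int_0^T\!\!\int j\chi^4=\frac1\kappa\int\big(r(x,T)-r(x,0)\big)\chi^4+\int_0^T\!\!\int(\cosh\theta-1)(\chi^4)'' .
\]
The last integrand is at most $\frac12j\chi^4+C\kappa^{-2}$. It follows that
\[
\int_0^T\!\!\int_Jj\le C\varepsilon(\kappa)+C\kappa^{-1}\log(\kappa+2).
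\]
Thus $v+\kappa\sinh\theta=-\theta_x/2$ tends to $0$ in $L^2(J\times(0,T))$ as $\kappa\to\infty$, uniformly in $n$.

It remains to show that $g=\sinh\theta$ is precompact for fixed $\kappa$. The bound on $j$ bounds $\cosh\theta$ in $L^3$, and then $g_x$ in $L^{3/2}$ by H\"older's inequality. Moreover,
\[
g_t=-g_{xxx}+\partial_x\big(\tfrac32g\theta_x^2+2\kappa^2g^3\big)
\]
is bounded in $L^1(0,T;H^{-4}(J))$. By the Aubin--Lions lemma \cite[Corollary 4]{Sim}, $g$ is precompact in $L^{3/2}(J\times(0,T))$. Interpolation with the $L^3$ bound gives precompactness in $L^2$.
\end{proof}

\subsection{Proof of the main theorem}

We restore the index $n$. Objects without an index now belong to the limit.

\begin{proof}[Proof of part (i)]
The statements on admissible sequences were proved in Section \ref{semibounded}. By Proposition \ref{compact}, every subsequence has a further subsequence along which $v_n\to v$ in $L^2(0,T;L^2_{\loc})$, and $v_n(\cdot,t)\to v(\cdot,t)$ in $L^2_{\loc}$ for almost every $t$. Call such times \emph{good}. The time $0$ is good as well. Then
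\[
u_n=\partial_xv_n+v_n^2\to u:=\partial_xv+v^2
\]
in $L^1(0,T;H^{-1}_{\loc})$, and in $H^{-1}_{\loc}$ at good times. We identify $u$ at a good time $t$.

\emph{Step 1: the spectral transform at time $t$.} The potential $u(\cdot,t)$ satisfies $\LL_{u(\cdot,t)}\ge1$. The standard fundamental systems of $u_n(\cdot,t)$ converge to that of $u(\cdot,t)$. By (\ref{order}), the matrices $\mathsf T_n(z)$ of Cauchy data of $Y_n(\cdot,t,z)$ at $x=0$ are therefore locally bounded in $z$. Along a further subsequence they converge to a real entire matrix $\mathsf T$ with determinant $1$.

So $Y_n(\cdot,t,z)$ converges to a fundamental system $Y(\cdot,t,z)$ of $\LL_{u(\cdot,t)}$. Put $\psi_\pm=Y_1\pm m_\pm Y_2$. By Fatou's lemma the limits satisfy (\ref{plus1}), (\ref{minus2}) and (\ref{order}). By (\ref{minus1}) and (\ref{Poisson}) they also satisfy
\begin{equation}\label{limit}
\log\big\|e^{i(kb+4k^3t)}\psi_-(\cdot,t,k)\big\|_{(-\infty,b)}\le\varepsilon(|k|)\frac{|k|^2}{\eta}+C\log|k+2i|,\qquad\eta\ge1 .
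\end{equation}
In particular $\psi_\pm$ are Weyl solutions of $\LL_{u(\cdot,t)}$, with Cauchy data $\mathsf Te_\pm$. By (\ref{M}) the Weyl matrix of this operator is $\mathsf TM\mathsf T^\top$, so its spectral measure is $\mathsf T\,d\Sigma\,\mathsf T^\top$. Consequently
\[
\mathcal F_tf(z)=\int f(x)Y(x,t,z)\,dx
\]
extends to a unitary map of $L^2(\R)$ onto $L^2(\Sigma)$ that diagonalizes $\LL_{u(\cdot,t)}$. This proves the unitary equivalence.

\emph{Step 2: the extremal problem.} Put $\psi=\psi_-(\cdot,t,i)$, a positive function. We claim that
\begin{equation}\label{R}
\mathcal R(x,t)=\int_{-\infty}^x\psi(y,t)^2dy .
\end{equation}
If $f$ has compact support in $(-\infty,x]$, then $\mathcal F_tf\in\mathcal B(x,t)$ by (\ref{order}) and (\ref{limit}), and $(\mathcal F_tf)_-(-1)=\int f\psi$. This gives the inequality $\ge$ in (\ref{R}).

Conversely, let $F\in\mathcal B(x,t)$ and $f=\mathcal F_t^{-1}F$. Let $g\in L^2$ have compact support in $(x,\infty)$, and put $G=\mathcal F_tg$. By (\ref{type}) and (\ref{plus1}), $F_-G_+/W$ decays exponentially on every ray in the upper $k$-half-plane. The entire function (\ref{entire0}) therefore tends to $0$ on all these rays. It has finite order by the mean value bound, so it vanishes by the Phragm\'en--Lindel\"of principle. Thus
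\begin{equation}\label{res}
\int f\,(\LL_{u(\cdot,t)}-z)^{-1}g\,dy=\frac{F_-(z)G_+(z)}{W(z)} .
\end{equation}
Multiply by $-z$ and let $z\to-\infty$. We get $\int fg=0$ for all such $g$, so $f$ vanishes on $(x,\infty)$.

By the formula for the Green function, the left side of (\ref{res}) now equals $W^{-1}G_+\int f\psi_-$. Choosing $g$ with $G_+(-1)\ne0$, we find $F_-(-1)=\int_{-\infty}^xf\psi$. The Cauchy--Schwarz inequality completes the proof of (\ref{R}).

Formula (\ref{formula}) follows from (\ref{R}), also at $t=0$. It shows that $u$ and $\psi$ are determined by $q$. Hence the whole sequence $u_n$ converges. The same subsequence argument, together with (\ref{order}) and dominated convergence in $t$, gives $\psi_n\to\psi$ in $L^2(0,T;L^2_{\loc})$.

\emph{Step 3: the initial condition.} By (\ref{mono}), (\ref{Cacc}) and (\ref{minus2}),
\begin{equation}\label{tail}
\|\psi_n(\cdot,t)\|_{(-\infty,a)}\le Ce^{a}\qquad\text{for all }a\le0 .
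\end{equation}
So $\mathcal R_n=\int_{-\infty}^x\psi_n^2$ converges to $\mathcal R$ at good times.

Let $t_j\to0$ be good times and let $a<x$. Let $F_j$ be the image under $\mathcal F_{t_j}$ of $\psi(\cdot,t_j)1_{(a,x)}$, normalized in $L^2$. By (\ref{order}) the $F_j$ form a normal family. By (\ref{order}), (\ref{limit}) and Fatou's lemma, every limit point lies in the unit ball of $\mathcal B(x,0)$. Hence $\limsup_j\|\psi(\cdot,t_j)\|^2_{(a,x)}\le\mathcal R(x,0)$. With (\ref{tail}) this gives $\limsup_j\mathcal R(x,t_j)\le\mathcal R(x,0)$.

On the other hand, (\ref{Lax}) implies
\[
(\partial_t+\partial_x^3)\mathcal R_n=6\big((\partial_x\psi_n)^2-\psi_n^2\big)\ge-6\,\partial_x\mathcal R_n .
\]
So $\int\chi\mathcal R(\cdot,t_j)\ge\int\chi\mathcal R(\cdot,0)-C_\chi t_j$ for every test function $\chi\ge0$. The two inequalities give $\mathcal R(\cdot,t_j)\to\mathcal R(\cdot,0)$ in $L^1_{\loc}$. These functions are monotone and the limit is continuous, so the convergence is locally uniform.
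\end{proof}

\begin{proof}[Proof of part (ii)]
Fix $B\in(B_*,6t)$ and $a\in\R$, and take $T=t$. We first show that for regular data
\begin{equation}\label{converse}
I(B)\le C+C\log^-\|\psi_+(\cdot,t,i)\|_{(a,\infty)},
\end{equation}
where $\log^-s=\max(0,-\log s)$ and $C$ is independent of $n$.

Let $f$ have norm $1$ and compact support in $[a,\infty)$. Let $\phi$ be the second function in (\ref{Jost}), so that $|\phi|\le\Pi$ by (\ref{plus1}). For large real $k_0$ we have $Bk_0^2\le a+6tk_0^2-d$. Let $\Delta(k_0)$ be the upper half of the disc with center $k_0$ and radius $1/(8k_0^2)$. By (\ref{plus2}) and (\ref{basic}),
\[
\Lambda(Bk_0^2,k)\le\log\Pi+\log^-|\phi(k)|,\qquad k\in\Delta(k_0).
\]
The left side is subharmonic in $k$ and invariant under conjugation. Hence
\[
\Lambda(Bk_0^2,k_0)\le C\log k_0+Ck_0^4\iint_{\Delta(k_0)}\log^-|\phi|\,dp\,d\eta .
\]
A given point belongs to $\Delta(k_0)$ only for $k_0$ in a set of measure $O(p^{-2})$. If $\Omega$ is the union of the half-discs, it follows that
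\begin{equation}\label{area}
I(B)\le C+C\iint_\Omega\log^-|\phi|\,dp\,d\eta .
\end{equation}

For $0<\tau<1/2$ put $k_\tau(s)=s-\tau/(s+i)$. On the closed upper half-plane $\im k_\tau(s)\ge\tau|s+i|^{-2}$, so $|\phi(k_\tau(s))|\le(|s+i|/\tau)^C$. Also $k_\tau(i\sqrt{1-\tau})=i$. The Poisson inequality for $\log|\phi\circ k_\tau|$ at the point $i\sqrt{1-\tau}$ gives
\[
\int_\R\frac{\log^-|\phi(k_\tau(s))|}{1+s^2}\,ds\le C\log\frac1\tau+C\log^-|\phi(i)| .
\]
The map $(s,\tau)\mapsto k_\tau(s)$ on $\R\times(0,1/2)$ covers $\Omega$, and its Jacobian is $O((1+s^2)^{-1})$. Integrate in $\tau$, use (\ref{area}), and optimize over $f$. This proves (\ref{converse}).

For the limit $q$ we have $I(B)=\infty$. By Fatou's lemma the integrals formed with $q_n$ tend to infinity. So $\psi_{n,+}(\cdot,t,i)\to0$ in $L^2(a,\infty)$ for every $a$. Since $W_n(-1)\to W(-1)\ne0$, (\ref{Wr}) gives $\|\psi_n(\cdot,t)\|_J\to\infty$.

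Finally, undo the Galilean transformation, and suppose that $u_n$ is bounded in $L^2(J\times(0,t))$ along a subsequence. The function $w=\partial_x\log\psi_{n,+}$ satisfies (\ref{Riccati}) with $\kappa^2=-z_0$. Take a real $\chi\in C_c^\infty(J)$ with $\int\chi^4=1$. Multiplying the first equation in (\ref{Riccati}) by $\chi^4w^2$ and integrating by parts gives
\[
\int\chi^4w^4\,dx\le C\big(1+\|u_n\|_J^2\big).
\]
By the second equation, $\int\chi^4\log\psi_{n,+}(x,t)\,dx$ is then bounded. By Jensen's inequality this contradicts $\|\psi_{n,+}(\cdot,t)\|_J\to0$.
\end{proof}

\subsection{Proof of the corollary}

\begin{proof}
By (\ref{local}), a bounded piece of $q$ contributes only $O(\log k)$ to $\Lambda$. We may therefore assume that the conditions on $q$ hold on all of $(0,\infty)$.

For the first assertion we use a trace formula, as in \cite{DK}, and a bisection, as in \cite{CK}. For an interval $J$ let $\mathsf A_J(k)$ be the transfer matrix in the variables $(\psi,\psi'/k)$. Let $1/a_J(k)$ be the transmission coefficient of $q1_J$. For real $k$ we have $|a_J|\ge1$ and $\|\mathsf A_J\|\le2|a_J|$. The Faddeev--Zakharov trace formula \cite{ZF} gives
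\[
\int_\R k^2\log|a_J(k)|\,dk\le C\int_Jq^2 .
\]

Let $N\ge2$ be a power of $2$, let $N\le k\le2N$, and put $y=4BN^2$. Then $\int_0^y|q|\le CN^3$. Bisect $(0,y)$ repeatedly with respect to $|q|\,dx$. After $O(\log N)$ generations every piece carries mass at most $1$. Each interval $(0,x)$ with $x\le y$ is a union of at most one interval from each generation and a part of a final piece. Thus
\[
\Lambda(y,k)\le C\log N+\sum_J\log|a_J(k)|,
\]
where the sum runs over all generations. Therefore
\[
\int_N^{2N}\Lambda(Bk^2,k)\frac{dk}{k^2}\le C\frac{\log N}{N}+C\frac{\log N}{N^4}\int_0^{4BN^2}q^2 .
\]
This is summable over dyadic $N$.

If $q=o(x)$, then $|q|\le k^2/2$ on $(0,Bk^2)$ for large $k$. For a real solution, the logarithmic derivative of $\psi'^2+(k^2-q)\psi^2$ is at most $2|q'|/k^2$ there. So $\Lambda(Bk^2,k)\le C\log k+k^{-2}\int_0^{Bk^2}|q'|$, and the second assertion follows from Fubini's theorem.

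For the last assertion put $y_j=4^j$ and $N_j=j^{1/4}2^j$. Define
\[
q(x)=\sqrt{y_j}\,(1+\cos2N_jx)\quad\text{on }(y_j,2y_j),\quad j\ge1,
\]
and $q=0$ elsewhere. We drop the index $j$ and consider $k^2=N^2+\sqrt y\,(1+\tau)$ with $|\tau|\le1/4$. These $k$ fill an interval of length $\asymp\sqrt y/N$ near $N$. On $(y,2y)$ the equation is
\[
\psi''+N^2\psi=\sqrt y\,(\cos2Nx-\tau)\psi .
\]
By variation of constants, its monodromy matrix over the period $\pi/N$ is similar to
\[
-\begin{pmatrix}1&0\\0&1\end{pmatrix}-\frac\epsilon4\begin{pmatrix}0&1+2\tau\\1-2\tau&0\end{pmatrix}+O(\epsilon^2),\qquad\epsilon=\frac{\pi\sqrt y}{N^2}.
\]
For large $j$ it has an eigenvalue of modulus at least $1+c\epsilon$. The transfer matrix over the $\lfloor yN/\pi\rfloor$ full periods thus has norm at least $\exp(cy^{3/2}/N)$. By (\ref{Sturm}) this norm is at most $Ck^4e^{2\Lambda(2y+1,k)}$. Hence $\Lambda(2y+1,k)\ge c'y^{3/2}/N$.

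For any $B>0$ and large $j$ we have $2y+1\le Bk^2$. So the $j$-th interval contributes at least $c''y^2/N^4=c''/j$ to $I(B)$. Therefore $I(B)=\infty$ for all $B>0$.
\end{proof}

\section{Conclusions}\label{conclusions}

For semibounded data, the decay assumption at $+\infty$ in \cite{Ryb} can be replaced by the convergence of the logarithmic integrals (\ref{Szego}). Nothing weaker will do if the Lax system is to survive the passage to the limit. The criterion restricts neither the size nor the smoothness of $q$ on any bounded set, and it imposes nothing at $-\infty$. Since bounded data satisfy it, (\ref{extremal}) and (\ref{formula}) provide an inverse spectral transform in the setting of Zakharov's question.

Three matters are not settled here. First, when $0<B_*<\infty$ we locate the breakdown time only between $B_*/12$ and $B_*/6$. The number $12$ comes from the group velocity $12k^2$ of small radiation. The number $6$ matches the solution $x/(1-6t)$, since $B_*=1$ when $q(x)=x$ for $x>0$.

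Second, $u$ solves (\ref{KdV}) in the same sense as the $H^{-1}$ solutions of \cite{KV}: it is the unique limit of classical solutions. We do not claim that $u^2$ is defined in general, nor do we address uniqueness among solutions obtained in other ways.

Third, part (ii) of Theorem \ref{MainThm} rules out convergence of the eigenfunctions and local $L^2$ bounds for $u_n$. We have not proved that it also rules out convergence of the $u_n$ alone in the sense of distributions.

\end{document}
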